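\documentclass{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\open}{\mathrm{open}}
\newcommand{\closed}{\mathrm{closed}}
\newcommand{\ren}{\mathrm{ren}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
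\DeclareMathOperator{\dv}{div}

\title{Genus zero string amplitudes at every place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brown and Dupont lifted the tree-level open string amplitude to a series of motivic multiple zeta values, and proved that the Frobenius at infinity turns this series into the closed string amplitude. We extend their theorem to every place of $\QQ$, for any number of particles. The Frobenius at $p$ produces a series of $p$-adic multiple zeta values. We show that it converges on the open polydisc of radius $p^{1-1/(p-1)}$, which is optimal, and that its values at positive integers are rational numbers, given by the KLT formula with $-1$ replaced by $p$.

We deduce supercongruences for constant terms on $\M_{0,N}$, among them the leading coefficients of cellular integrals, and a Gross--Koblitz formula for string amplitudes over finite fields.
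\end{abstract}

\maketitle

\section{Introduction}

\subsection{The beta function}
The case of four particles shows what to expect. Normalise Euler's beta function by
\begin{equation}\label{beta}
F(s,t)=\frac{st}{s+t}\,\beta(s,t)=\exp\Big(\sum_{k\geq2}\frac{(-1)^{k-1}\zeta(k)}{k}\big((s+t)^k-s^k-t^k\big)\Big).
\end{equation}
The Virasoro--Shapiro amplitude is $F(-s,-t)^{-1}\beta(s,t)$. Its expansion arises from that of $\beta$ on replacing $\zeta(k)$ with the single-valued zeta value $(1-(-1)^k)\zeta(k)$.

Now put an odd prime $p$ in the place of $-1$, and let $s,t$ be positive integers. The Taylor expansion of Morita's gamma function \cite[Chapter 11]{Cohen} gives an identity in $\QQ_p$:
\begin{equation}\label{betap}
\frac{F(s,t)}{F(ps,pt)}=\binom{ps+pt}{ps}\binom{s+t}{s}^{-1}
=\exp\Big(\sum_{k\geq3\text{ odd}}\frac{\zeta^{(p)}(k)}{k}\big((s+t)^k-s^k-t^k\big)\Big).
\end{equation}
Here $\zeta^{(p)}(k)=-p^kL_p(k,\chi^{1-k})$, and $\chi$ is the Teichm\"uller character. The same holds for $p=2$ if $s,t$ are even. Thus the series \eqref{beta} reappears with $p$-adic zeta values as coefficients. It accounts for the congruences of Wolstenholme and Jacobsthal between binomial coefficients, and by the Gross--Koblitz formula \cite{GK} its values at rational points compute Jacobi sums. We shall prove these statements for any number of particles.

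\subsection{String amplitudes with $N$ particles}
Let $N=n+3$, and let $t_1,\dots,t_n$ be the simplicial coordinates on $\M_{0,N}$, with $t_0=0$ and $t_{n+1}=1$. Put
\[f^s=\prod(t_j-t_i)^{s_{ij}},\qquad |f|^s=\prod|t_j-t_i|^{s_{ij}},\]
where $0\le i<j\le n+1$ and $(i,j)\ne(0,n+1)$, and set $s_{ji}=s_{ij}$. For $\sigma\in\Sigma_n$, extended to fix $0$ and $n+1$, let $X_\sigma=\{0<t_{\sigma(1)}<\dots<t_{\sigma(n)}<1\}$, oriented by $dt=dt_1\wedge\dots\wedge dt_n$. The open string amplitude of a logarithmic $n$-form $\omega$ is
\[I^{\open}_\sigma(\omega,s)=\int_{X_\sigma}|f|^s\,\omega .\]
We use the Parke--Taylor forms and the forms of Mafra, Schlotterer and Stieberger \cite{MSS}:
\[\nu_\sigma=\frac{dt}{\prod_{k=1}^{n+1}(t_{\sigma(k)}-t_{\sigma(k-1)})},\qquad
\theta_\sigma=\prod_{k=1}^n\Big(\sum_{0\le j<k}\frac{s_{\sigma(j)\sigma(k)}}{t_{\sigma(k)}-t_{\sigma(j)}}\Big)\,dt .\]
The analogue of \eqref{beta} is the $n!\times n!$ matrix $F(s)_{\sigma\tau}=I^{\open}_\sigma(\theta_\tau,s)$.

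Brown and Dupont \cite[Theorems 1.2 and 1.3]{BD2} construct, after making certain choices, a Laurent series $I^{\mm}_\sigma(\omega,s)$ of motivic multiple zeta values with period $I^{\open}_\sigma(\omega,s)$. They prove that the de Rham projection $\pi^{\mm,\dR}$, followed by the single-valued period map, sends it to the closed string amplitude. We write $\s_{-1}$ for the single-valued period map, which evaluates a de Rham period on the Frobenius at infinity. Together with the KLT relations (see \cite[\S7]{BD2}, \cite{Stieberger}), their theorem reads
\begin{equation}\label{BD}
\s_{-1}\,\pi^{\mm,\dR}I^{\mm}_\sigma(\omega,s)=I^{\closed}_\sigma(\omega,s)=\sum_\tau \big(F(-s)^{-1}\big)_{\sigma\tau}\,I^{\open}_\tau(\omega,s).
\end{equation}

For a prime power $q=p^k$, let $\s_q$ evaluate a de Rham period on the $k$th power of the crystalline Frobenius at $p$ (\S\ref{sect:periods}). Up to normalisation, $\s_p$ sends de Rham multiple zeta values to Deligne's $p$-adic multiple zeta values. Define
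\[I^{(q)}_\sigma(\omega,s)=\s_q\,\pi^{\mm,\dR}I^{\mm}_\sigma(\omega,s),\qquad \rho_p=p^{1-1/(p-1)} .\]

\begin{theorem}\label{thm:main}
Let $N\ge4$, and let $q$ be a power of a prime $p$.
\begin{enumerate}
\item The series $I^{(q)}_\sigma(\omega,s)$ is linear in $\omega$ and independent of the choices made in $I^{\mm}$. Once its poles are cleared, it converges for $|s_{ij}|_p<\rho_p$. For $q=p$ this radius is optimal.
\item Let the $s_{ij}$ be positive integers, even if $p=2$. Then $F(qs)\in\mathrm{GL}_{n!}(\QQ)$, and the sum of the series is the rational number
\begin{equation}\label{main}
\s_q\,\pi^{\mm,\dR}I^{\mm}_\sigma(\omega,s)=\sum_\tau \big(F(qs)^{-1}\big)_{\sigma\tau}\,I^{\open}_\tau(\omega,s).
\end{equation}
\end{enumerate}
\end{theorem}

The values \eqref{main} determine the series, and \eqref{BD} is the same formula with $q=-1$. We shall see that the matrix $F^{(q)}(s)_{\sigma\tau}=I^{(q)}_\sigma(\theta_\tau,s)$ is a power series with constant term $1$. By \eqref{main} it interpolates $F(qs)^{-1}F(s)$. It also has a meaning at integer points of arbitrary signs.

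\begin{theorem}\label{thm:cong}
\begin{enumerate}
\item For all integers $s_{ij}$, even if $p=2$, one has in $H^n_{\dR}(\M_{0,N})\otimes\QQ_p$
\[[f^{qs}\nu_\sigma]=\sum_\tau F^{(q)}(-s)_{\sigma\tau}\,[f^s\nu_\tau].\]
\item Let $p\geq5$ and $e\ge1$. For all positive integers $s_{ij}$,
\[F(p^es)^{-1}F(p^{e-1}s)\equiv1\pmod{p^{3e}}.\]
Let $A(s)$ be the iterated residue of $f^s\nu_\sigma$ at any fixed zero-dimensional boundary stratum of $\Mb_{0,N}$. For all integers $s_{ij}$,
\[A(p^es)\equiv A(p^{e-1}s)\pmod{p^{3e}}.\]
\end{enumerate}
\end{theorem}

The numbers $A(s)$ include the binomial coefficients and both sequences of Ap\'ery numbers, for which the congruence is known (see \cite{Straub} and its references). They also include the leading coefficients of Brown's cellular integrals, in the sense explained in \S\ref{sect:examples}. For these it was conjectured by McCarthy, Osburn and Straub \cite{MOS}.

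At rational points, the same series computes the analogue of the closed string integral over a finite field. As in \cite[\S6]{BD2}, call $s$ \emph{generic} if $d\log f^s$ has non-integral residue along every boundary divisor of $\Mb_{0,N}$.

\begin{theorem}\label{thm:GK}
Let $\chi$ be the Teichm\"uller character of $\FF_q^\times$. Let $a_{ij}$ be positive integers, even if $p=2$, such that $s=a/(q-1)$ is generic. Let $\Delta$ be the diagonal matrix of the signs of $f^a$ on the $X_\sigma$. Then $R=F(s)^{-1}\Delta F(qs)$ has rational entries, and for all $m\geq1$
\[\sum_{t\in\M_{0,N}(\FF_{q^m})}\chi\big(\mathrm{N}_{\FF_{q^m}/\FF_q}f^a(t)\big)=(-1)^n\Tr\Big(\big(R\,F^{(q)}(s)\big)^m\Big).\]
\end{theorem}

The sum depends only on $a$ modulo $q-1$, so positivity and parity are no restriction. Non-generic characters are not treated here.

The archimedean statement was conjectured in \cite{Stieberger,ST}. Other proofs and extensions are found in \cite{SS,VZ,BBZ,BMRS,BD3}, and all concern the infinite place. That a Frobenius matrix should be analytic in the exponents is the Boyarsky principle \cite{Boyarsky,Dwork}. Values of the $p$-adic gamma and zeta functions occur in the Frobenius matrices of hypergeometric and Calabi--Yau equations \cite{Kedlaya,BV}. Rosen \cite{Rosen} expands many combinatorial sums, for fixed parameters and large $p$, in $p$-adic multiple zeta values. To our knowledge, the identification of the entire Frobenius matrix of $\M_{0,N}$ with the motivic string amplitude is new for $N\ge5$.

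\subsection{Contents}
Section \ref{sect:log} describes the logarithmic de Rham complexes that we need. In \S\ref{sect:ren} we show that the construction of $I^{\mm}$ relies only on integration by parts and factorisation. In \S\ref{sect:frob} we define a Frobenius which is analytic in $s$. The three theorems are proved in \S\S\ref{sect:amp}, \ref{sect:cong} and \ref{sect:finite}.

\section{Dihedral coordinates and logarithmic complexes}\label{sect:log}

\subsection{Dihedral coordinates}
We follow \cite[\S2]{BD2}. Write $\M=\M_{0,N}$. Its compactification $\Mb$ is smooth and projective over $\ZZ$, and the boundary $D$ has simple normal crossings. Let $\Omega^k$ be the $\QQ$-space of global logarithmic $k$-forms. Let $s_G$ be the residue of $\omega_s=d\log f^s$ along a component $G$ of $D$.

A dihedral structure $\delta$ labels the edges of an $N$-gon by the marked points. It defines a cell $X^\delta$, and for each chord $c$ a cross-ratio $u_c$ which vanishes on a divisor $D_c$ bounding the cell. Put $\alpha_c=d\log u_c$ and $B_\delta=\sum_cD_c$. Then $\omega_s=\sum_c s_c\alpha_c$, and the $s_c$ span the same lattice as the $s_{ij}$. The divisor $D_c$ is the product of the moduli spaces of the two polygons cut out by $c$. On it, $u_{c'}$ equals $1$ if $c'$ crosses $c$, and is a dihedral coordinate for the other $c'\neq c$.

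The faces $X_K$ of $X^\delta$, and the strata $D_K$ of $B_\delta$, are indexed by sets $K$ of non-crossing chords. Cells are always oriented. We orient $X_c$ so that $du_c$, followed by the orientation of $X_c$, is that of $X^\delta$, and we normalise residues by $\Res_c(\alpha_c\wedge\eta)=\eta|_{D_c}$ for $\eta$ regular along $D_c$. Both conventions are iterated. By \cite[Theorem 1.1]{BD2}, the term of lowest degree in the open amplitude is
\begin{equation}\label{I0}
I^0_\delta(\omega,s)=\sum_{K\text{ triangulation}}\frac{\Res_K\omega}{s_K},\qquad s_K=\prod_{c\in K}s_c .
\end{equation}

\subsection{Logarithmic complexes}
Let the $s_{ij}$ lie in a $\QQ$-algebra $\Lambda$. For a divisor $E$ supported on $D$, set
\[C_s(E)=\big(\Omega^\bullet_{\Mb}(\log D)(E)\otimes\Lambda,\ \nabla_s=d+\omega_s\big),\qquad H_s(E)=\mathbb{H}^n(\Mb,C_s(E)),\qquad H_s=H_s(0).\]
If $D=A+B$, then $C_0(-B)$ computes $H^\bullet_{\dR}(\Mb\setminus A,B\setminus A)$, and its Hodge spectral sequence degenerates \cite{Deligne}. Since logarithmic forms span the cohomology of $\M$, the sheaves $\Omega^k_{\Mb}(\log D)$ have no higher cohomology. Hence
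\[H_s=(\Omega^n\otimes\Lambda)\big/\omega_s\wedge(\Omega^{n-1}\otimes\Lambda).\]

\begin{lemma}\label{lem:shift}
Let $G$ have multiplicity $m$ in $E$. If $s_G-m$ is invertible, then $C_s(E-G)\to C_s(E)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Let $z$ be a local equation of $G$. Contraction with $z\,\partial/\partial z$ defines a canonical operator $\iota_G$ on the quotient complex, and $\nabla_s\iota_G+\iota_G\nabla_s=s_G-m$.
\end{proof}

Resolve $C_s(-B_\delta)$ by the restrictions of $C_s(0)$ to the strata $D_K$, with the signs of the cellular boundary of $X^\delta$. The sheaves $\Or_{D_K}$ have no higher cohomology. Therefore $H^n(\Mb,\Or(-B_\delta))$ is the zeroth cellular homology of the closed cell, and the sum over the oriented vertices identifies it with the base ring, even over $\ZZ$. Projection onto forms of degree zero thus gives a map
\[\eps_\delta:H_s(-B_\delta)\longrightarrow H^n(\Mb,\Or(-B_\delta))\otimes\Lambda=\Lambda .\]
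For $s=0$ its source is the de Rham realisation of the motive $H^\delta=H^n(\M^\delta,\partial\M^\delta)$, where $\M^\delta$ is the complement of $D-B_\delta$. There $\eps_\delta$ kills the first step of the Hodge filtration, and agrees with integration over $X^\delta$ on the weight zero part, which is spanned by constants at the vertices. By the definition of the de Rham projection \cite[\S4]{BD1},
\begin{equation}\label{proj}
\pi^{\mm,\dR}[H^\delta,X^\delta,\omega]^{\mm}=[H^\delta,\eps_\delta,\omega]^{\dR}.
\end{equation}

\begin{lemma}\label{lem:eps}
If the $s_c$ are invertible, then $H_s(-B_\delta)=H_s$ and $\eps_\delta=I^0_\delta(\,\cdot\,,s)$.
\end{lemma}
\begin{proof}
The first claim is Lemma \ref{lem:shift}. Let $\iota_K$ be the product of the $\iota_{D_c}$ for $c\in K$. These operators anticommute, so the identity in the previous proof shows that $(\iota_K\omega/s_K)_K$ is a cocycle of the resolution lifting $\omega$. Its components at the vertices are the terms of \eqref{I0}.
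\end{proof}

\subsection{Two dual bases}
Write $D=D_++D_-$, where $D_-$ consists of the components along which some $t_i$ is infinite. Each $B_\sigma$ lies in $D_+$, so $\eps_\sigma$ is defined on $H_s(-D_+)$. If all $s_{ij}>0$, then $s_G>0$ on $D_+$ and $s_G<0$ on $D_-$.

\begin{lemma}\label{lem:bases}
\begin{enumerate}
\item The map $(\eps_\sigma):H_s(-D_+)\to\Lambda^{n!}$ is an isomorphism.
\item If $s_G$ is invertible for all $G\subset D_+$, then $H_s(-D_+)=H_s$, and the basis dual to $(\eps_\sigma)$ is $(\theta_\sigma)$.
\item The $\nu_\sigma$ are a basis of $H_s(-D_-)$. Up to a common sign, the cup product
\[H_s(-D_-)\otimes H_{-s}(-D_+)\longrightarrow\mathbb{H}^{2n}(\Mb,C_0(-D))=\Lambda\]
sends $\nu_\sigma\otimes y$ to $\eps_\sigma(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Y\subset\mathbb{A}^n$ be the union of the hyperplanes $t_i=t_j$. The map $\Mb\setminus D_-\to\mathbb{A}^n$ is proper and is an isomorphism away from $Y$, so $C_0(-D_+)$ computes $H^\bullet(\mathbb{A}^n,Y)$. All non-empty intersections of the hyperplanes are affine spaces. This cohomology is therefore of weight zero, and equals that of the real loci: it lies in degree $n$, and the bounded chambers $X_\sigma$ are a basis of its dual. By degeneration, $H^j(\Mb,\Omega^k_{\Mb}(\log D)(-D_+))=0$ unless $(k,j)=(0,n)$. This gives (1) for every $s$.

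(2) By Lemmas \ref{lem:shift} and \ref{lem:eps} and symmetry, we must show that $I^0_\sigma(\theta_{\mathrm{id}},s)$ is $1$ for $\sigma=\mathrm{id}$ and $0$ otherwise. If $m$ of the $t_k$ approach $1$ at scale $z$, then $dt$ contributes $z^{m-1}dz$, and at most $m-1$ factors of $\theta_{\mathrm{id}}$ become infinite. So there is no pole on such a divisor, and $I^0_\sigma(\theta_{\mathrm{id}},s)$ does not involve the $s_{k,n+1}$. We may therefore compute it from the integral with $s_{n,n+1}=0$. The integrand is then a derivative in $t_n$, and integrates to zero unless $\sigma(n)=n$. In that case we get the same integral in $n-1$ variables, with $s_{k,n+1}+s_{kn}$ in place of $s_{k,n+1}$. Conclude by induction.

(3) The Serre dual of $\Omega^k_{\Mb}(\log D)(-D_+)$ is $\Omega^{n-k}_{\Mb}(\log D)(-D_-)$. So $H_s(-D_-)$ is freely spanned by the logarithmic $n$-forms with poles in $D_+$, and the cup product is Serre duality. The form $\nu_\sigma$ has its poles on $B_\sigma$ and residue $1$ at each oriented vertex, so it corresponds to $\eps_\sigma$.
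\end{proof}

\section{Renormalisation by integration by parts}\label{sect:ren}

\subsection{Admissible families}
Conditions of the following kind appear in \cite{Alm} for convergent integrals, and in \cite{CEH} for amplitudes. Let $\Bbbk$ be a field of characteristic zero.

\begin{definition}
An \emph{admissible family} consists of linear maps $I_\delta:\Omega^n\to(\prod_cs_c)^{-1}\Bbbk[[s]]$, one for each oriented cell of each $\M_{0,N}$, such that:
\begin{enumerate}
\item[(i)] they are invariant under relabelling of the marked points, change sign with the orientation, and satisfy $I_\delta(1)=1$ for a positively oriented point;
\item[(ii)] $\sum_cs_cI_\delta(\alpha_c\wedge\eta)=0$ for all $\eta\in\Omega^{n-1}$;
\item[(iii)] $\big(s_cI_\delta(\omega)\big)|_{s_c=0}=I_c(\Res_c\omega)$ for every chord $c$.
\end{enumerate}
Here $I_K$ denotes the tensor product of the maps attached to the factors of the oriented face $X_K$.
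\end{definition}

Introduce symbols $\ell_c$ with $d\ell_c=\alpha_c$. Define $J_\delta$ on $\Omega^n[\ell]$ by letting $J_\delta(\ell^m\omega/m!)$ be the coefficient of $\prod s_c^{m_c}$ in $I_\delta(\omega)$. Let $r_c$ be the ring homomorphism which kills $\ell_{c'}$ and $\alpha_{c'}$ if $c'$ equals or crosses $c$, and keeps the other generators. On forms, $r_c\eta=\Res_c(\alpha_c\wedge\eta)$. Sorting the monomials of $I_\delta(\omega)$ by their negative exponents and iterating (iii) gives
\begin{equation}\label{polar}
I_\delta(\omega)=\sum_K\frac1{s_K}\,J_K\big(r_K(e^{\sum s_c\ell_c})\Res_K\omega\big).
\end{equation}
The terms of (ii) with no negative exponent give, by (iii), the Stokes formula
\begin{equation}\label{stokes}
J_\delta(d\eta)+\sum_cJ_c(r_c\eta)=0\qquad\text{for }\eta\in\Omega^{n-1}[\ell].
\end{equation}

\subsection{Counter-terms}
The formal integrands of \cite[\S4]{BD2} are sums of terms $(\prod u_c^{m_c})\omega$, where each $m_c$ is a linear form in the Mandelstam variables $s_{c'}$ with coefficients in $\mathbb{N}$. Call a term \emph{regulated} if $m_c\ne0$ whenever $\Res_c\omega\ne0$. By (iii) we can evaluate $I_\delta$ on it by substituting $m_c$ for $s_c$.

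Recall two operations from \cite{BD2}. The map $R_c$ takes the polar part along $D_c$ and sets $u_{c'}=1$ for $c'$ crossing $c$. Let the edges on the two sides of $c$ be $a_1,\dots,a_k$ and $b_1,\dots,b_l$, in cyclic order. Let $g$ be the product of the forgetful maps onto $\{a_1,\dots,a_k,b_1\}$ and $\{b_1,\dots,b_l,a_1\}$. Then $f_c=(u_c,g)$ identifies $X^\delta$ with $(0,1)\times X_c$. Both $R_c$ and $f_c^*$ preserve regulated terms.

\begin{lemma}\label{lem:counter}
If $\Omega$ is a regulated integrand on $X_c$ and $m\neq0$, then
$I_\delta(u_c^m\alpha_c\wedge g^*\Omega)=m^{-1}I_c(\Omega)$.
\end{lemma}
\begin{proof}
We may suppose that $\Omega$ is a single term with form $\omega$, and that $m$ and the exponents of $\Omega$ are independent variables. A chord which does not separate $a_1$ from $b_1$ survives under one of the forgetful maps. A chord which cuts off $\{b_{j+1},\dots,b_l,a_1,\dots,a_i\}$ survives unless $i\in\{1,k\}$ and $j\in\{1,l\}$. So only $c$ and the chord $c'$ cutting off $\{b_2,\dots,b_l,a_1\}$ do not survive, and $c'$ is the only chord with exponent zero in $u_c^mg^*\Omega$.

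The form $\eta=g^*\omega$ is regular along $D_{c'}$, so we may substitute these exponents in (ii). The terms pulled back by $g$ vanish for degree reasons. By (iii), what remains is
\[m\,I_\delta(u_c^m\alpha_c\wedge g^*\Omega)+I_{c'}(g^*\Omega|_{D_{c'}})=0 .\]
The map $g:X_{c'}\to X_c$ is induced by relabellings. It reverses orientation, since these faces are the ends $u_c=1$ and $u_c=0$ of $(0,1)\times X_c$. Now use (i).
\end{proof}

\subsection{Logarithms}
A monomial $\ell^m\omega$ is \emph{convergent} if every chord $b$ with $\Res_b\omega\ne0$ is crossed by a chord $b'$ with $m_{b'}\ge1$. In \cite[\S5.3]{BD2} a logarithm is removed from a convergent monomial $\ell_c\Omega$ as follows. Insert a new edge at an endpoint of $c$. This gives a dihedral structure $\delta'$ and a forgetful map $g$ with $g^*u_c=u_{c_1}u_{c_2}$. One replaces $\ell_c\Omega$ by $\alpha_{c_2}\wedge g^*\Omega$, which is a sum of convergent monomials. We orient $X^{\delta'}$ so that the two integrals agree.

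\begin{lemma}\label{lem:log}
$J_\delta(\ell_c\Omega)=J_{\delta'}(\alpha_{c_2}\wedge g^*\Omega)$.
\end{lemma}
\begin{proof}
Write $\Omega=\ell^m\omega$ and apply \eqref{stokes} to $\eta=\ell_{c_2}\,g^*\Omega$, for which $d\eta=\alpha_{c_2}\wedge g^*\Omega$. Let $c'$ be a chord lying over a chord $b$ of $\delta$. If $\omega$ is regular along $D_b$, then $r_{c'}g^*\omega$ is the pull-back of $\omega|_{D_b}=0$. Otherwise $\ell_c\ell^m$ is divisible by some $\ell_{b'}$ with $b'$ crossing $b$. All chords over $b'$ cross $c'$, so again $r_{c'}\eta=0$.

There remain the two faces where the new point meets a neighbour. Both are copies of $X^\delta$, and $\eta$ restricts to $0$ on one and to $\ell_c\Omega$ on the other. The signs in \eqref{stokes} are those of the usual Stokes formula, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $I$ be admissible, and let $\psi$ be a homomorphism from the algebra of effective motivic periods of $\mathcal{MT}(\ZZ)$ to $\Bbbk$. Suppose that
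\[I_\delta(\omega)|_{s=0}=\psi[H^\delta,X^\delta,\omega]^{\mm}\]
for all $N$, all $\delta$, and all $\omega$ without poles on $B_\delta$. Then $I_\delta(\omega)=\psi\,I^{\mm}_\delta(\omega,s)$ for all $\omega$, and for every lift $I^{\mm}$ constructed in \cite[\S5]{BD2}.
\end{proposition}
\begin{proof}
Let $\Omega=(\prod u_c^{s_c})\omega$. The algebraic identity $\Omega=\sum_Kf_K^*(R_K\Omega)^{\ren}$ of \cite[\S4.6]{BD2} and Lemma \ref{lem:counter} give
\[I_\delta(\omega)=\sum_Ks_K^{-1}I_K(\Omega_K^{\ren}),\]
with $\Omega^{\ren}_K$ as in \cite[\S4.7]{BD2}. Every $R_c$ kills $\Omega_K^{\ren}$. By \eqref{polar}, we therefore obtain $I_K(\Omega^{\ren}_K)$ by expanding $u_c^m=\exp(m\ell_c)$ and applying $J_K$. Only convergent monomials occur \cite[\S5.2]{BD2}. By Lemma \ref{lem:log}, their logarithms can be removed in any order. We arrive at products of numbers $J_{\delta'}(\omega')=I_{\delta'}(\omega')|_{s=0}$, where $\omega'$ has no poles on $B_{\delta'}$. By definition, $I^{\mm}$ is the same expression in the $[H^{\delta'},X^{\delta'},\omega']^{\mm}$.
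\end{proof}

\section{Frobenius for cohomology with coefficients}\label{sect:frob}

\subsection{$p$-adic periods}\label{sect:periods}
For $H\in\mathcal{MT}(\ZZ)$, the space $H_{\dR}\otimes\QQ_p$ carries a crystalline Frobenius $\varphi_p$. It is functorial, compatible with tensor products, and equal to $p$ on $\QQ(-1)$ \cite{Yam1,CU}. For $q=p^k$ we obtain the algebra homomorphism
\[\s_q[H,\lambda,\omega]^{\dR}=\lambda(\varphi_p^k\,\omega).\]
On $H^\bullet(\Mb\setminus A,B\setminus A)$, the map $\varphi_p$ is the Frobenius of logarithmic crystalline cohomology with compact supports along $B$ \cite{Faltings,Yam2}. The latter is computed by the de Rham complex of the logarithmic tube around the graph of Frobenius \cite{Shiho}. We shall use a thinner tube, on which $f^s$ can be transported for all $s$ in a large polydisc.

\subsection{The Frobenius correspondence}
Fix $\rho<\rho_p$ in $p^{\QQ}$. Let $\Lambda$ be a $\QQ_p$-affinoid algebra in which the $s_{ij}$ have spectral norm at most $\rho$. As $r$ decreases to $1/p$, the supremum of $|\log h|_p$ on $|h-1|_p<r$ tends to $1/p$. Choose $r\in p^{\QQ}$, with $1/p<r<1$, such that $\rho$ times this supremum is less than $p^{-1/(p-1)}$.

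Cover the $p$-adic completion of $\Mb$ by affine opens $U$ with \'etale coordinates $z_1,\dots,z_n$, such that $D\cap U$ is defined by $z_1\cdots z_n=0$ and each $z_i$ is either invertible or defines a single component. Put
\[Z_U=U^{\mathrm{an}}\times\{|h_1-1|_p<r,\ \dots,\ |h_n-1|_p<r\}.\]
Let $\pr:Z_U\to U^{\mathrm{an}}$ be the projection. Let $\phi:Z_U\to U^{\mathrm{an}}$ be the unique map which lifts Frobenius and satisfies $\phi^*z_i=h_iz_i^p$. If $u$ is a unit on $U$ times a Laurent monomial in the $z_i$, then
\[h_u=\phi^*u/\pr^*u^p\ \in\ 1+(p,h_1-1,\dots,h_n-1)\,\Or(U)[[h_1-1,\dots,h_n-1]],\]
so $|h_u-1|_p<r$. Applied to the coordinates of another chart, this shows that the $Z_U$ glue to a rigid space $Z$ with two maps $\pr,\phi:Z\to\Mb^{\mathrm{an}}$. Applied to the $t_j-t_i$, it shows that
\[g_s=\exp\Big(\sum s_{ij}\log h_{t_j-t_i}\Big)\]
is analytic on $Z\times\operatorname{Sp}\Lambda$. This function takes the place of $|f|^{2s}$ in the closed string integrand. It satisfies $d\log g_s=\phi^*\omega_s-\pr^*\omega_{ps}$. Therefore
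\begin{equation}\label{chain}
\eta\longmapsto g_s\,\phi^*\eta
\end{equation}
maps $C_s(E)$ to the logarithmic de Rham complex of $Z$, twisted by $\pr^*(pE)$ and equipped with the differential $d+\pr^*\omega_{ps}$.

Locally $\pr$ is a product with an open polydisc. By the Poincar\'e lemma for open polydiscs and rigid GAGA, $\pr^*$ identifies the cohomology of this complex with that of $C_{ps}(pE)$. We obtain a $\Lambda$-linear map
\[\Phi:H_s(E)\longrightarrow H_{ps}(pE),\]
and likewise in other degrees. If $E\le0$, we compose it with the map to $H_{ps}(E)$. It is unchanged when $r$ is decreased. It commutes with change of $\Lambda$, with enlargement of $E$, and with relabelling of the marked points; for the last, note that $\log h_{-1}=0$.

\begin{lemma}\label{lem:frob}
\begin{enumerate}
\item For $s=0$ and $E=-B$, where $0\le B\le D$, one has $\Phi=\varphi_p$.
\item If $s_c=0$ in $\Lambda$, then $\Res_c\circ\,\Phi=p\,(\Phi\otimes\Phi)\circ\Res_c$ on $H_s$.
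\item $\Phi$ is compatible with the cup product of Lemma \ref{lem:bases}.
\item If the $s_{ij}$ are integers, $\Phi$ commutes with the isomorphisms $f^s:H_s(E)\to H_0(E-\dv f^s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The space $Z$ is open in the logarithmic tube around the graph of Frobenius, and $\pr,\phi$ are the restrictions of its two projections.

(2) Let $Z',Z''$ be the correspondences for the factors of $D_c$. In a chart where $z_1$ defines $D_c$, forgetting $h_1$ gives a map $\pr^{-1}(D_c)\to Z'\times Z''$. It is independent of the chart and commutes with $\pr$ and $\phi$. Since $s_c=0$, the function $g_s$ restricts to the pull-back of the product of the corresponding functions on $Z'$ and $Z''$. Now take the residue of \eqref{chain} along $\pr^{-1}(D_c)$, using $\phi^*d\log z_1=p\,d\log z_1+d\log h_1$.

Parts (3) and (4) follow from $g_sg_{-s}=1$ and $g_s\,\pr^*f^{ps}=\phi^*f^s$.
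\end{proof}

\section{$p$-adic string amplitudes}\label{sect:amp}

\subsection{Laurent expansion}
Let $\Lambda$ be the algebra of the closed polydisc $|s_{ij}|_p\le\rho$, and let $q=p^k$. The iterate $\Phi^k$ maps $H_s$ to $H_{qs}$.

\begin{proposition}\label{prop:amp}
For every choice of the lift $I^{\mm}$,
\begin{equation}\label{padic}
\s_q\,\pi^{\mm,\dR}I^{\mm}_\delta(\omega,s)=I^0_\delta(\Phi^k\omega,\,qs)\quad\in\quad\Big(\prod_cs_c\Big)^{-1}\Lambda .
\end{equation}
\end{proposition}
\begin{proof}
The right-hand side is well defined by Lemma \ref{lem:eps}. We check that it is admissible. Condition (i) is clear, and (ii) holds because it is a $\Lambda$-linear function on $H_s$. By \eqref{I0}, the residue of $I^0_\delta(\,\cdot\,,qs)$ at $s_c=0$ is $q^{-1}I^0_c(\Res_c(\cdot),qs)$. Lemma \ref{lem:frob}(2) cancels the factor $q^{-1}$, which gives (iii).

A form $\omega$ without poles on $B_\delta$ defines a class in $H_s(-B_\delta)$. By Lemma \ref{lem:eps}, the right-hand side is then $\eps_\delta(\Phi^k\omega)\in\Lambda$. By Lemma \ref{lem:frob}(1) and \eqref{proj}, its value at $s=0$ is $\s_q\pi^{\mm,\dR}[H^\delta,X^\delta,\omega]^{\mm}$. Apply Proposition \ref{prop:criterion}.
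\end{proof}

Since $\rho<\rho_p$ is arbitrary, this proves Theorem \ref{thm:main}(1) apart from optimality. By Lemma \ref{lem:bases}, $F^{(q)}(s)$ is the matrix of
\[\Phi^k:H_s(-D_+)\to H_{qs}(-D_+)\]
in the coordinates $\eps_\sigma$. Its entries therefore lie in $\Lambda$. The lowest term of an admissible family is $I^0$, by \eqref{polar}, so $F^{(q)}(0)=1$.

\subsection{Positive integer points}
\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
The point $s$ lies in the polydisc of convergence. Recall that $s_G>0$ on $D_+$ and $s_G<0$ on $D_-$. For large $m$, Lemma \ref{lem:shift} shows that both inclusions
\[C_0(-\dv f^s)\ \subset\ C_0(mD_--D_+)\ \supset\ C_0(-D_+)\]
are quasi-isomorphisms. So multiplication by $f^s$ gives an isomorphism, defined over $\QQ$,
\[\kappa_s:H_s\longrightarrow H_0(-D_+)=H^n_{\dR}(\mathbb{A}^n,Y).\]
It sends $\omega$ to the class of the polynomial form $f^s\omega$. The target has weight zero, so $\eps_\sigma(\kappa_s\omega)=\int_{X_\sigma}f^s\omega$. In particular $F(s)$, and likewise $F(qs)$, is rational and invertible.

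By Lemma \ref{lem:frob}(4) and $F^{(q)}(0)=1$, we have $\kappa_{qs}\Phi^k=\kappa_s$. The functions $f^s$ and $f^{qs}$ have the same sign on $X_\sigma$, since $(q-1)s$ is even. Hence
\[I^{\open}_\sigma(\omega,s)=I^{\open}_\sigma(\Phi^k\omega,qs),\]
where the rational functional on the right is extended $\QQ_p$-linearly. By \eqref{padic} and Lemma \ref{lem:bases}(2), the coordinates of $\Phi^k\omega$ in the basis $\theta_\tau$ of $H_{qs}$ are the $I^{(q)}_\tau(\omega,s)$. So the right-hand side is $\sum_\tau F(qs)_{\sigma\tau}I^{(q)}_\tau(\omega,s)$, which proves \eqref{main}.
\end{proof}

\subsection{The radius of convergence}
The following lemma completes the proof of Theorem \ref{thm:main}.

\begin{lemma}
For $N\geq4$, the series $(\prod_cs_c)\,I^{(p)}_\sigma(\nu_\sigma,s)$ does not converge on the closed polydisc of radius $\rho_p$.
\end{lemma}
\begin{proof}
Taking residues along $n-1$ non-crossing chords reduces us to $N=4$. There $F^{(p)}=\exp L$, where $L$ is the sum in \eqref{betap}. Let $\varpi^{p-1}=-p$ and $(s,t)=(\varpi/p)(x,y)$, so that the polydisc becomes $|x|_p,|y|_p\le1$.

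For odd $k\geq3$, the number $L_p(k,\chi^{1-k})$ has valuation $-1-v_p(k-1)$ if $p-1$ divides $k-1$, and is integral otherwise \cite{Cohen}. Put $j=(k-1)/(p-1)$. In the second case the $k$th term of $L/\varpi$ has valuation at least $j-v_p(k)>0$. In the first it has valuation at least $j-1-v_p(k(k-1))$. This is positive except when $k=p$ is odd, or $k=3$ and $p=2$. It follows that $L/\varpi$ is integral, and reduces to a non-zero multiple of
\[\big((x+y)^p-x^p-y^p\big)/p\quad(p\text{ odd}),\qquad xy(x+y)\quad(p=2).\]
Since $\varpi^{m-1}/m!$ is integral, $\exp L=1+\varpi G$ for an integral series $G$. If $G$ converged on the closed polydisc, its reduction $\bar G$ would be a polynomial. Taking logarithms, $L/\varpi$ would reduce to $\bar G-\bar G^p$, whose leading form is a $p$th power. Neither polynomial displayed above is a $p$th power.
\end{proof}

\section{Integer points and supercongruences}\label{sect:cong}

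\subsection{Divisibility of the coefficients}
\begin{lemma}\label{lem:div}
For $p\ge5$, the series $F^{(p)}-1$ has coefficients in $p^3\ZZ_p$ and no terms of degree less than $3$.
\end{lemma}
\begin{proof}
The coefficients of degree $w$ are images of motivic multiple zeta values of weight $w$ \cite[\S5.4]{BD2}. Their de Rham projections vanish for $w=1,2$.

Let $\omega'$ be a logarithmic $w$-form on $\M_{0,w+3}$, defined over $\ZZ$ and without poles on $B_\delta$. Its class lies in the $w$th step of the Hodge filtration of integral logarithmic crystalline cohomology. Frobenius sends the ideal of a divided power envelope, and all one-forms, into multiples of $p$. So it sends this step into multiples of the $p^j/j!$ with $j\ge w$; this is Mazur's estimate \cite{Mazur}. As $\eps_\delta$ is integral,
\[v_p\big(\eps_\delta(\varphi_p\omega')\big)\ \ge\ \min_{j\ge w}v_p(p^j/j!)\ \geq\ w-\frac{w-1}{p-1}.\]

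The $\theta_\tau$ are $\ZZ[s]$-combinations of logarithmic forms over $\ZZ$. All operations in the proof of Proposition \ref{prop:criterion} are defined over $\ZZ$, except for the denominators $m!=\prod m_c!$ of the exponential. A coefficient of degree $w$ is thus a $\ZZ$-combination of products of the above periods, of total weight $w$, each divided by some $m!$ with $\sum m_c\le w$. Its valuation is at least $w-2(w-1)/(p-1)\ge(w+1)/2$. Being an integer, it is at least $3$ when $w\ge4$. When $w=3$ the factorials are units, and each period has valuation at least its weight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cong}]
Frobenius acts by $p^n$ on $\mathbb{H}^{2n}(\Mb,C_0(-D))=H^{2n}_c(\M)$. By Lemmas \ref{lem:bases}(3) and \ref{lem:frob}(3),
\[\sum_\tau F^{(q)}(-s)_{\sigma\tau}\,\Phi^k\nu_\tau=q^n\nu_\sigma\qquad\text{in }H_{qs}(-D_-).\]
Indeed, if $\Phi^k\nu_\sigma=\sum_\tau G_{\sigma\tau}\nu_\tau$, the compatibility with the cup product reads $G\,F^{(q)}(-s)=q^n$. Now let $s$ be an integer point, multiply by $f^{qs}$, and pass to $H^n_{\dR}(\M)=H_0(mD)$ for $m$ large. This is the realisation of a sum of copies of $\QQ(-n)$. So Lemma \ref{lem:frob}(4) gives $[f^{qs}\Phi^k\nu_\tau]=q^n[f^s\nu_\tau]$, which proves (1).

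By Lemma \ref{lem:div}, $F^{(p)}(p^{e-1}s)\equiv1\pmod{p^{3e}}$ at every integer point $s$. The first congruence of (2) now follows from \eqref{main}. For the second, apply the iterated residue to (1). The residues of the $f^s\nu_\tau$ are integers, because these forms have integral Laurent expansions in dihedral coordinates at the stratum.
\end{proof}

\subsection{Examples}\label{sect:examples}
Let $N=5$ and let all $s_{ij}=1$. The vectors $(1,\pm1)$ are eigenvectors of $F(s)$ and $F(5s)$. By the integral formulae of Selberg and Aomoto, the eigenvalues are $1/10$ and $1/12$ for $F(s)$, and $1/21841260$ and $1/28540512$ for $F(5s)$. Hence $F^{(5)}(s)$ has eigenvalues
\[1+17473\cdot5^3\qquad\text{and}\qquad1+19027\cdot5^3 .\]
The term of degree three in the real expansion of $F$ has eigenvalues $11\zeta(3)$ and $29\zeta(3)$ at $s$. Replacing $\zeta(3)$ by $\zeta^{(5)}(3)\equiv3\cdot5^3$ reproduces both numbers modulo $5^4$.

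The cellular integrals of \cite{Brown} have the form $\int_{X^\delta}u^m\nu$, where $u$ is a unit on $\M$ and $\nu$ is the Parke--Taylor form of a second dihedral structure. Their part of highest weight depends only on the class of $u^m\nu$ in $H^n_{\dR}(\M)$. When this class is $A(m)[\nu]$, we call $A(m)$ the leading coefficient. This is the cohomological form of the definition in \cite{MOS}, and it presupposes no linear independence of multiple zeta values. After relabelling, $\nu=\pm\nu_\sigma$ and $u=\pm f^s$, and $A(m)$ is, up to a fixed sign, the residue of $u^m\nu$ at a vertex of $X_\sigma$. Theorem \ref{thm:cong} gives the conjectured congruence
\[A(mp^e)\equiv A(mp^{e-1})\pmod{p^{3e}}\qquad(p\ge5).\]

\section{String amplitudes over finite fields}\label{sect:finite}

\begin{proof}[Proof of Theorem \ref{thm:GK}]
Both $s$ and $qs=s+a$ are generic. By \cite[\S6]{BD2}, the algebraic de Rham cohomology of $(\M,\nabla_s)$ is $H_s$, placed in degree $n$, and the $X_\sigma$ give a basis of its dual. Multiplication by $f^a$ is an isomorphism $H_{qs}\to H_s$ over $\QQ$. Integration over the $X_\sigma$ shows that its matrix in the bases $\theta_\tau$ is $R$.

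The connection $\nabla_s$ is an overconvergent Kummer isocrystal on $\M_{\FF_p}$. Its exponents along $D$ are rational, hence not $p$-adic Liouville numbers. By the comparison theorem of Baldassarri and Chiarellotto \cite{BC}, its de Rham cohomology maps isomorphically to its rigid cohomology. The lift $t_i\mapsto t_i^p$ gives a section of $\pr$ over a strict neighbourhood of the tube of $\M_{\FF_p}$, because $r>1/p$. Restricting \eqref{chain} to this section, we see that $RF^{(q)}(s)$ is the matrix of the map on rigid cohomology induced by
\[\eta(t)\longmapsto f^a\,\exp\Big(\sum s_{ij}\log\frac{t_j^q-t_i^q}{(t_j-t_i)^q}\Big)\,\eta(t^q).\]
At a point with $t_i^q=t_i$, the multiplier equals $f^a\exp(-\log f^a)=\chi(f^a)$. So this is the Frobenius of the Kummer $F$-isocrystal of $\chi(f^a)$ over $\FF_q$.

Let $\lambda_1,\dots,\lambda_{n!}$ be the eigenvalues of $RF^{(q)}(s)$. The trace formula for a smooth affine variety \cite{ELS} gives
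\[\sum_{t\in\M(\FF_{q^m})}\chi\big(\mathrm{N}f^a(t)\big)^{-1}=(-1)^n\sum_i(q^n/\lambda_i)^m\qquad(m\ge1).\]
The $\ell$-adic Kummer sheaves of $\chi(f^a)^{\pm1}$ are tame, with non-trivial monodromy around each component of $D$. Their cohomology therefore equals their compactly supported cohomology, and lies in degree $n$. By Poincar\'e duality, $\lambda\mapsto q^n/\lambda$ exchanges the Frobenius eigenvalues of the two sheaves. Those of $\chi(f^a)$ are thus the $\lambda_i$.
\end{proof}

\begin{remark}
Let $K$ be a local field with residue field $\FF_q$. Let $\chi_{ij}$ be complex quasi-characters of $K^\times$ which induce $\chi^{a_{ij}}$ on the units, for a fixed complex embedding of the values of $\chi$. The closed string integral has the analogue $\int_{K^n}\prod\chi_{ij}(t_j-t_i)\,|dt|$, in the manner of Freund and Olson \cite{FO}. By genericity, the residue discs of $\Mb(K)$ which meet $D$ contribute zero. Where it converges, the integral is therefore $(-q)^{-n}\Tr(RF^{(q)}(s))$.
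\end{remark}

\begin{example}
Let $N=4$, $q=5$ and $a=(1,1)$. Then $R=F(\frac54,\frac54)/F(\frac14,\frac14)=\frac5{12}$. By Lemma \ref{lem:div}, the Jacobi sum $\sum_t\chi(t(1-t))=-1-2\chi(2)$ is congruent to $-\frac5{12}$ modulo $5^4$. Indeed $\chi(2)\equiv182$, and both sides are congruent to $260$.
\end{example}

\begin{thebibliography}{99}
\bibitem{Alm} J. Alm, \emph{Formal weights in Kontsevich's formality construction and multiple zeta values}, arXiv:1410.8377.
\bibitem{BC} F. Baldassarri, B. Chiarellotto, \emph{Algebraic versus rigid cohomology with logarithmic coefficients}, in: Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.
\bibitem{BBZ} K. Baune, J. Broedel, F. Zerbini, \emph{Closed-string amplitude recursions from the Deligne associator}, arXiv:2412.17579.
\bibitem{BV} F. Beukers, M. Vlasenko, \emph{Frobenius structure and $p$-adic zeta values}, arXiv:2302.09603.
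\bibitem{Boyarsky} M. Boyarsky, \emph{$p$-adic gamma functions and Dwork cohomology}, Trans. Amer. Math. Soc. 257 (1980).
\bibitem{BMRS} R. Britto, S. Mizera, C. Rodriguez, O. Schlotterer, \emph{Coaction and double-copy properties of configuration-space integrals at genus zero}, arXiv:2102.06206.
\bibitem{Brown} F. Brown, \emph{Irrationality proofs for zeta values, moduli spaces and dinner parties}, Mosc. J. Comb. Number Theory 6 (2016).
\bibitem{BD1} F. Brown, C. Dupont, \emph{Single-valued integration and double copy}, J. Reine Angew. Math. 775 (2021).
\bibitem{BD2} F. Brown, C. Dupont, \emph{Single-valued integration and superstring amplitudes in genus zero}, Comm. Math. Phys. 382 (2021), arXiv:1910.01107.
\bibitem{BD3} F. Brown, C. Dupont, \emph{Lauricella hypergeometric functions, unipotent fundamental groups of the punctured Riemann sphere, and their motivic coactions}, arXiv:1907.06603.
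\bibitem{CU} A. Chatzistamatiou, S. \"Unver, \emph{On $p$-adic periods for mixed Tate motives over a number field}, Math. Res. Lett. 20 (2013).
\bibitem{CEH} A. S.-K. Chen, H. Elvang, A. Herderschee, \emph{Emergence of string monodromy in effective field theory}, arXiv:2212.13998.
\bibitem{Cohen} H. Cohen, \emph{Number theory, Volume II}, Springer, 2007.
\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971) and 44 (1974).
\bibitem{Dwork} B. Dwork, \emph{On the Boyarsky principle}, Amer. J. Math. 105 (1983).
\bibitem{ELS} J.-Y. \'Etesse, B. Le Stum, \emph{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I}, Math. Ann. 296 (1993).
\bibitem{Faltings} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem{FO} P. Freund, M. Olson, \emph{Non-archimedean strings}, Phys. Lett. B 199 (1987).
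\bibitem{GK} B. Gross, N. Koblitz, \emph{Gauss sums and the $p$-adic $\Gamma$-function}, Ann. of Math. 109 (1979).
\bibitem{Kedlaya} K. Kedlaya, \emph{Frobenius structures on hypergeometric equations}, arXiv:1912.13073.
\bibitem{MSS} C. Mafra, O. Schlotterer, S. Stieberger, \emph{Complete $N$-point superstring disk amplitude I, II}, Nucl. Phys. B 873 (2013).
\bibitem{Mazur} B. Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. 98 (1973).
\bibitem{MOS} D. McCarthy, R. Osburn, A. Straub, \emph{Sequences, modular forms and cellular integrals}, Math. Proc. Cambridge Philos. Soc. 168 (2020).
\bibitem{Rosen} J. Rosen, \emph{The completed finite period map and Galois theory of supercongruences}, Int. Math. Res. Not. (2019).
\bibitem{SS} O. Schlotterer, O. Schnetz, \emph{Closed strings as single-valued open strings: a genus-zero derivation}, J. Phys. A 52 (2019).
\bibitem{Shiho} A. Shiho, \emph{Crystalline fundamental groups II}, J. Math. Sci. Univ. Tokyo 9 (2002).
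\bibitem{Stieberger} S. Stieberger, \emph{Closed superstring amplitudes, single-valued multiple zeta values and the Deligne associator}, J. Phys. A 47 (2014).
\bibitem{ST} S. Stieberger, T. Taylor, \emph{Closed string amplitudes as single-valued open string amplitudes}, Nucl. Phys. B 881 (2014).
\bibitem{Straub} A. Straub, \emph{Multivariate Ap\'ery numbers and supercongruences of rational functions}, Algebra Number Theory 8 (2014).
\bibitem{VZ} P. Vanhove, F. Zerbini, \emph{Single-valued hyperlogarithms, correlation functions and closed string amplitudes}, Adv. Theor. Math. Phys. 26 (2022).
\bibitem{Yam1} G. Yamashita, \emph{Bounds for the dimensions of $p$-adic multiple $L$-value spaces}, Doc. Math., extra volume (2010).
\bibitem{Yam2} G. Yamashita, \emph{$p$-adic Hodge theory for open varieties}, C. R. Math. Acad. Sci. Paris 349 (2011).
\end{thebibliography}

\end{document}
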